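\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rmds}[thm]{Reminders}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\F{\mathbb F}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fd{\mathfrak d}
\def\fm{\mathfrak m}\def\fn{\mathfrak n}\def\fY{\mathfrak Y}
\def\cJ{\mathcal J}\def\cO{\mathcal O}\def\cK{\mathcal K}
\def\cT{\mathcal T}\def\cU{\mathcal U}
\def\la{\langle}\def\ra{\rangle}

\begin{document}

\title[Multiplier ideals are not computable]{Multiplier ideals of normal
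varieties\\ are not computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14F18, 13A35; Secondary 03D35, 14B05, 14M25}

\keywords{Multiplier ideal, big test element, log canonical singularity,
$F$-pure ring, cusp singularity, Schottky group, tag system, undecidability.}

\begin{abstract}
In characteristic zero, the counterpart of the ideal of big tight closure test
elements is the multiplier ideal of de Fernex and Hacon. The main result of
this paper is that no algorithm computes it. There is a single normal affine
variety $X$ over $\Q$, with one singular point, which is log canonical, such
that membership in the multiplier ideals $\cJ(X,\fa)$ is undecidable. The
construction does not depend on the characteristic. Over $\F_p$ it gives one
$F$-pure ring whose big test elements are known, but whose big $\fa$-test
elements cannot be recognized by any algorithm.
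\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{\it Introduction}

Once test elements are known to exist, one would like to know which elements
they are. This paper studies that question, mainly in its characteristic zero
form.

Let $A$ be an $F$-finite domain of prime characteristic $p$. Its big test
elements, together with $0$, form the big test ideal $\tau(A)$. For a non-zero
ideal $\fa$, the big $\fa$-test elements of Hara and Yoshida \cite{HY} form an
ideal $\tau(A,\fa)$ in the same way. Big test elements are especially easy to
find in $F$-pure rings.

\begin{thm}[R. Y. Sharp {\cite[\S 8]{Sharp}}]\label{sharp}
Let $A$ be an excellent $F$-pure ring, and let $c$ lie in no minimal prime of
$A$. If $A_c$ is Gorenstein and weakly $F$-regular, then $c$ is a big test
element for $A$.
\end{thm}

Now let $X=\Spec A$ be a normal variety of characteristic zero, whose canonical
divisor need not be $\Q$-Cartier. Let $w$ be the valuation of a prime divisor
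on a normal birational model $X'$ of $X$, and choose $K_{X'}$ and $K_X$
compatibly. For integers $j\geq1$ and real $t\geq0$, set
\begin{gather*}
a_j(w):=1+w(K_{X'})-\tfrac1j\,w(\cO_X(-jK_X)),\\
\cJ_j(X,\fa^t):=\{f\in A: w(f)+a_j(w)>t\,w(\fa)\text{ for all }w\}.
\end{gather*}
The ideal $\cJ_j(X,\fa^t)$ can be read off from one log resolution, which
depends on $j$ but not on $t$. It can only grow when $j$ is replaced by a
multiple.

\begin{thm}[T. de Fernex and C. D. Hacon {\cite[\S\S 4, 5]{dFH}}]
The family $(\cJ_j(X,\fa^t))_{j\geq1}$ has a largest member $\cJ(X,\fa^t)$.
This is also the largest of the usual multiplier ideals
$\cJ((X,\Delta),\fa^t)$, where $\Delta$ runs over the boundaries for which
$K_X+\Delta$ is $\Q$-Cartier.
\end{thm}

We write $\cJ(X)$ when $\fa=A$, and call $X$ {\em log canonical\/} if, for some
$j$, we have $a_j(w)\geq0$ for all $w$. The relation between $\cJ$ and $\tau$
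under reduction modulo $p$ is discussed in \cite{dFDTT}.

If $X$ is $\Q$-Gorenstein, then resolution of singularities computes
$\cJ(X,\fa)$. There are practical algorithms for smooth $X$ \cite{Shibuta}, and
for test ideals of $\Q$-Gorenstein rings \cite{Katzman,ST,M2}. Without the
$\Q$-Gorenstein hypothesis, these ideals are known to have irrational jumping
numbers \cite{Urbinati,Ajit}. One can still compute each $\cJ_j$, but it is only
the ascending chain condition that guarantees that the answer is eventually
reached. We shall show that there is no way to tell when this has happened. The
following result is proved as Theorem \ref{main}.

\vspace{0.1in}
\noindent{\bf Theorem.} {\it There is a normal, log canonical affine variety
$X=\Spec A$ over $\Q$, of dimension $25$ and smooth away from one rational
point, with the following property. No algorithm decides, given $f\in A$ and an
ideal $\fa$ cosupported at that point, whether $f\in\cJ(X,\fa)$.}
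\vspace{0.1in}

In particular, no computable function of $\fa$ gives an index $j$ for which
$\cJ_j(X,\fa)=\cJ(X,\fa)$. If the variety is allowed to vary, then the ideal
$\fa$ can be removed; this is Corollary \ref{noideal}.

\vspace{0.1in}
\noindent{\bf Corollary.} {\it No algorithm computes $\cJ(X)$ from the equations
of a normal affine variety $X$ over $\Q$.}
\vspace{0.1in}

The same construction can be made over $\F_p$ (Theorem \ref{mainp}). It yields
an $F$-pure normal affine domain $A$ with one singular point. By Theorem
\ref{sharp}, every non-zero element that vanishes at this point is a big test
element. Nevertheless, membership in the ideals $\tau(A,\fa)$ is undecidable.

These results do not determine whether one can decide that a ring is of klt
type, or that it is strongly $F$-regular; our examples have neither property.
Nor do they settle the question of Huneke, recalled in \cite{Sharp}, about
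elements $c$ for which $A_c$ is weakly $F$-regular.

The proof has three steps. In \S\S 1, 2, we construct a free subgroup of
$\SL_{25}(\Z)$ for which it is undecidable whether a given rational hyperplane
touches the limit set. In \S 3, we attach to this group a singularity whose
anticanonical sections are governed by the convex hull of the limit set. In
\S 4, we translate the question about hyperplanes into one about multiplier
ideals.

Several ideas are borrowed. Correspondence problems were used to obtain
undecidable properties of self-affine sets by Jolivet and Kari \cite{JK}, and
Carvalho \cite{Carvalho} has encoded tag systems in pairs of homomorphisms of
free groups. Lemma \ref{exists} is an elementary instance of convex
cocompactness in projective geometry \cite{DGK}. Our singularity is a version
with boundary of the cusps of Tsuchihashi \cite{Tsu}, and it is built by
Mumford's method of formal quotients \cite{Mumford}.

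\section{\it A tag system and two homomorphisms of free groups}

\begin{rmds}\label{tag}
A {\em $2$-tag system\/} consists of a finite alphabet $\cT$, a halting letter
$\mathsf H\in\cT$, and a non-empty word $P(x)$ for each letter
$x\neq\mathsf H$. If a word begins with $x\neq\mathsf H$, one step of the system
appends $P(x)$ and deletes the first two letters. A word $u$ {\em halts\/} if
finitely many steps lead to a word that begins with $\mathsf H$. There is a
$2$-tag system for which it is undecidable whether a given non-empty word halts:
see \cite{CM} and \cite{Rogozhin}. We fix such a system.
\end{rmds}

\begin{ntn}\label{graph}
Let $\mathsf F$ be the free group on $\cT\sqcup\{\alpha,\beta\}$. Form an
oriented graph with two vertices $v_0,v_1$ and the following labelled edges. At
each vertex there are two loops, labelled $\alpha$ and $\beta$. For each
$x\in\cT$ there is an edge from $v_1$ to $v_0$ labelled $x$ and, if
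$x\neq\mathsf H$, also an edge from $v_0$ to $v_1$ labelled $x$.

Let $h_1(e)$ be the label of the edge $e$. Choose distinct positive words $c_e$
in $\alpha,\beta$, all of the same length $L$, and set
\[
h_2(e):=\begin{cases}c_eP(x)c_e&\text{if $e$ goes from $v_0$ to $v_1$ and has
label $x$},\\ c_ec_e&\text{otherwise}.\end{cases}
\]
Extend $h_1,h_2$ multiplicatively to edge paths. Let $\Gamma_0$ be the
fundamental group of the graph at $v_0$, and let $|\gamma|$ be the length of the
reduced loop $\gamma$. The boundary of $\Gamma_0$ is the set $Z$ of infinite
reduced paths that start at $v_0$.

At each vertex, a label occurs on at most one outgoing and at most one incoming
edge. Hence $h_1$ takes reduced paths to reduced words. When $h_2$ is applied to
a reduced path, at most $L-1$ letters cancel at either end of the image of each
edge. So at least two letters of each image survive, and the reduced word begins
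with $\alpha^{\pm1}$ or $\beta^{\pm1}$. Thus both $h_i:\Gamma_0\to\mathsf F$ are
quasi-isometric embeddings. They extend to continuous injections of $Z$ into the
space of infinite reduced words.
\end{ntn}

\begin{lem}\label{queue}
Let $u$ be a non-empty word over $\cT$, and let $u'$ be $\alpha u$ or $\beta u$.
The equation $h_1(\zeta)=u'h_2(\zeta)$ has a solution $\zeta\in Z$ if and only
if $u$ does not halt.
\end{lem}

\begin{proof}
Consider a machine that starts at $v_0$, with $u'$ in a queue. At each step it
removes the first letter of the queue, follows the outgoing edge $e$ with that
label, and appends $h_2(e)$ to the queue. The queue is never empty, so the
machine stops only when it reads $\mathsf H$ at $v_0$. The letters
$\alpha,\beta$ do not change the vertex, and each letter in the queue eventually
reaches the front unless the machine stops. If we ignore $\alpha$ and $\beta$,
each journey from $v_0$ to $v_1$ and back performs one step of the tag system.
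So the machine runs forever if and only if $u$ does not halt. In that case its
path solves the equation.

Conversely, let $\zeta=e_1e_2\cdots$ be a solution. There is no cancellation
between $u'$ and $h_2(\zeta)$. Suppose that $e_1,\dots,e_i$ are positively
oriented, where $i\geq0$. Then the reduced word $u'h_2(\zeta)$ agrees with the
positive word $u'h_2(e_1\cdots e_i)$ in at least its first $i+1$ letters.
Therefore $e_{i+1}$ is positively oriented, and its label is letter number $i+1$
of that word. By induction, $\zeta$ is an infinite run of the machine.
\end{proof}

\section{\it A limit set and an invariant cone}

\begin{rmds}\label{schottky}
Embed $\mathsf F$ in $\SL_2(\Z)$ as a Schottky group, by using high powers of
hyperbolic matrices that have distinct fixed points. We need the following
standard facts. There is a continuous equivariant injection $y\mapsto[y]$ from
infinite reduced words to lines in $\R^2$. The operator norm $\|x\|$ grows
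exponentially with the length of $x\in\mathsf F$. If $x_n\to y$ and
$x_n^{-1}\to y'$, then every limit of $x_n/\|x_n\|$ has image $[y]$ and kernel
$[y']$. If, moreover, the $x_n$ stay at bounded distance from the initial
segments of $y$, then $x_n^{-1}\xi\to0$ for $\xi\in[y]$.
\end{rmds}

\begin{ntn}
Let $M\cong\Z^{25}$ be the lattice of integral forms $m(\xi,\eta)$ of bidegree
$(4,4)$ on $\R^2\times\R^2$, and let $N$ be the dual lattice. The group
$\Gamma_0$ acts on $\R^2\times\R^2$ through $(h_1,h_2)$. It therefore acts on
$M$ and $N$, with determinant $1$.

For $\zeta\in Z$, choose unit vectors $\xi_\zeta\in[h_1(\zeta)]$ and
$\eta_\zeta\in[h_2(\zeta)]$. Let $\lambda_\zeta\in N_\R$ be evaluation at
$(\xi_\zeta,\eta_\zeta)$, and set
\[
\lambda^*_\zeta:=\det(\xi_\zeta,\xi)^4\det(\eta_\zeta,\eta)^4\in M_\R.
\]
Then $\la\lambda^*_\zeta,\lambda_{\zeta'}\ra\geq0$, with equality only for
$\zeta=\zeta'$. The sets $\Lambda:=\{\lambda_\zeta:\zeta\in Z\}$ and
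$\Lambda^*:=\{\lambda^*_\zeta:\zeta\in Z\}$ are compact. We use the invariant
open convex cones
\[
\Theta:=\{m\in M_\R: m>0\text{ on }\Lambda\},\qquad
\Omega:=\{\omega\in N_\R:\omega>0\text{ on }\Lambda^*\}.
\]
The form $a_0:=|\xi|^4|\eta|^4\in M$ takes the value $1$ on $\Lambda$. So the
convex cone $H$ generated by $\Lambda$ is closed and pointed. Set
$Q:=H\cap\Omega$; this is $H$ with the origin and the rays through $\Lambda$
removed. Finally, let $\cK\subseteq Q$ be the compact set of all sums
$\lambda_\zeta+\lambda_{\zeta'}$ in which $\zeta$ begins with the loop $\alpha$
and $\zeta'$ begins with the loop $\beta$.
\end{ntn}

\begin{prop}\label{encode}
For a non-empty word $u$ over $\cT$, set
\[
m_u:=\det(\xi,\alpha u\eta)^2\det(\xi,\beta u\eta)^2\in M.
\]
If $u$ halts, then $m_u\in\Theta$. If $u$ does not halt, then $\la m_u,v\ra=0$
for some $v\in\cK$.
\end{prop}

\begin{proof}
We have $\la m_u,\lambda_\zeta\ra\geq0$, with equality precisely when $\zeta$
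solves one of the two equations in Lemma \ref{queue}. A solution of the first
equation begins with $\alpha$, and a solution of the second begins with $\beta$.
\end{proof}

\begin{lem}\label{dyn}
\begin{enumerate}
\item[(i)] If $\omega$ lies in a compact subset of $\Omega$, then the ray
through $\gamma\omega$ approaches the rays through $\Lambda$, uniformly as
$|\gamma|\to\infty$. If $\gamma_n\to\zeta$, then $|\gamma_n\omega|\to\infty$ and
the ray through $\gamma_n\omega$ tends to the ray through $\lambda_\zeta$. The
same statements hold for $\Theta$ and $\Lambda^*$.
\item[(ii)] Given compact subsets of $\Theta$ and of $\Omega$, there is
$\epsilon>0$ such that
$\la m,\gamma\omega\ra\geq\epsilon|\gamma|-\epsilon^{-1}$ for all
$\gamma\in\Gamma_0$ and all $m,\omega$ in those subsets.
\item[(iii)] The orbit of each $\lambda_\zeta$, and of each $\lambda^*_\zeta$,
accumulates at $0$.
\end{enumerate}
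\end{lem}

\begin{proof}
If $\gamma_n\to\zeta$ and $\gamma_n^{-1}\to\zeta'$, then \ref{schottky} gives
\[
\frac{\la m,\gamma_n\omega\ra}{\|h_1(\gamma_n)\|^4\|h_2(\gamma_n)\|^4}
\longrightarrow\la m,\lambda_\zeta\ra\la\lambda^*_{\zeta'},\omega\ra,
\]
uniformly for bounded $m$ and $\omega$. The denominator grows exponentially with
$|\gamma_n|$, and every sequence that tends to infinity in $\Gamma_0$ has a
subsequence of this kind. This proves (i) and (ii). For (iii), let $\gamma_n$
tend to $\zeta$ along the path $\zeta$. Then $h_1(\gamma_n)^{-1}\xi_\zeta$ and
$h_2(\gamma_n)^{-1}\eta_\zeta$ tend to $0$.
\end{proof}

Below, $\Gamma$ denotes a subgroup of finite index in $\Gamma_0$, which we shall
shrink several times. It still has boundary $Z$. Since $\Gamma_0$ is residually
finite, we can shrink $\Gamma$ so as to exclude any finite set of non-identity
elements.

\begin{defi}
A cone $C\subseteq N_\R$ is {\em admissible\/} for $\Gamma$ if
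\begin{enumerate}
\item[(a)] $C=\{0\}\cup\{\omega\in\Omega:\la b,\omega\ra\geq0\text{ for all }
b\in\Gamma B\}$ for some finite set $B\subseteq M\cap\Theta$;
\item[(b)] $C=\Gamma P$ for some rational polyhedral cone $P\subseteq C$ of
dimension $25$;
\item[(c)] $Q\subseteq\Int C$, and $a_0$ is an interior point of the dual cone
$C^\vee$.
\end{enumerate}
By Lemma \ref{dyn}(ii), the inequalities in (a) are locally finite in $\Omega$,
and each $b^\perp$ meets only finitely many translates of $P\setminus\{0\}$. So
the proper faces of $C$ are rational polyhedral cones, and they form finitely
many orbits.
\end{defi}

\begin{lem}\label{exists}
There is an admissible cone for $\Gamma_0$. It is admissible for every $\Gamma$.
\end{lem}

\begin{proof}
The set
$D:=\{\omega\in H:1=\la a_0,\omega\ra\leq\la a_0,\gamma\omega\ra\text{ for all }
\gamma\in\Gamma_0\}$ is compact. It misses $\Lambda$ by Lemma \ref{dyn}(iii), so
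$D\subseteq Q$. By Lemma \ref{dyn}(ii), $a_0$ attains a minimum on each orbit in
$Q$. Hence $Q=\R_{>0}\Gamma_0D$.

Let $D'$ be a compact neighbourhood of $D$ in $\Omega$, and set
$W:=\R_{>0}\Gamma_0D'$. By Lemma \ref{dyn}(i), the translates of $\R_{>0}D'$ are
locally finite in $\Omega$. So $W$ is closed in $\Omega$. Its frontier in
$\Omega$ is $\R_{>0}\Gamma_0D''$ for a compact set $D''\subseteq D'$ that is
disjoint from $H$. Each point of $D''$ is negative on some $b\in M\cap\Theta$,
because $H$ is closed and pointed. Finitely many such $b$ suffice for the whole
of $D''$. Let $B$ consist of these, together with finitely many points of
$M\cap\Theta$ that span a cone with $a_0$ in its interior.

Define $C$ by (a). Then (c) holds. The convex set $C\setminus\{0\}$ meets $W$
and misses its frontier, and so lies in $W$. Thus (b) holds with $P=C\cap P'$,
for any rational polyhedral cone $P'$ such that
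$D'\subseteq P'\subseteq\Omega\cup\{0\}$. For a subgroup $\Gamma$ of finite
index, enlarge $B$ and $P'$ by finitely many translates.
\end{proof}

The next lemma will ensure that our singularity is isolated. Recall that a cone
is {\em regular\/} if it is generated by part of a basis of $N$.

\begin{lem}\label{regular}
For some $\Gamma$ there is an admissible cone all of whose proper faces are
regular.
\end{lem}

\begin{proof}
Start with the cone $C$ of Lemma \ref{exists}. Shrink $\Gamma$ so that no proper
face contains two distinct points of one orbit, and fix $\nu\in N$ with
$-\nu\in\Int C$.

We first describe how to subdivide the boundary. Let $\rho$ be a lattice point
in the relative interior of a proper face $\kappa$ of dimension at least $2$.
Let $\rho'$ be a lattice point on the ray through $\rho+\epsilon\nu$, where
$\epsilon>0$ is small and rational. Then $\rho'$ lies beyond exactly those
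facets that contain $\kappa$. Let $C'$ be the convex cone generated by $C$ and
$\Gamma\rho'$. Each facet $\sigma\supseteq\kappa$ is replaced in $C'$ by the
cones $\sigma'+\R_{\geq0}\rho'$, where $\sigma'$ runs over the facets of
$\sigma$ that do not contain $\kappa$; the same happens for the translates of
$\sigma$. For polytopes, this is the usual realization of a stellar subdivision
\cite{ES}. The same verification applies here. Indeed, the linear form that
defines a new facet is close to that of $\sigma$, and so lies in $\Theta$. By
Lemma \ref{dyn}(ii), only finitely many of the required inequalities are then in
question, and no translate of $\rho$ other than $\rho$ lies in $\sigma$. For the
same reason, $C'$ is admissible when $\epsilon$ is small. Its proper faces again
contain no two distinct points of one orbit.

By doing this for the original faces, in decreasing order of dimension, we make
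the boundary simplicial. Suppose now that some facet has multiplicity greater
than $1$. Choose a non-zero lattice point $\rho=\sum t_i\rho_i$, where the
$\rho_i$ are the primitive generators of that facet and $0\leq t_i<1$. Each cone
$\sigma'+\R_{\geq0}\rho$ then has smaller multiplicity than the facet $\sigma$
from which it comes. We shall choose $\rho'$ so that this remains true for
$\sigma'+\R_{\geq0}\rho'$.

For each of the finitely many $\sigma'$ involved, the images $\bar\rho,\bar\nu$
in $N/(N\cap\R\sigma')\cong\Z^2$ are linearly independent. Let $\delta$ be the
product of all the integers $|\det(\bar\rho,\bar\nu)|$. Take
$\rho'=n\rho+\delta\nu$, with $n$ large and $n\equiv1\pmod\delta$. In a suitable
basis, $\bar\rho=(d,0)$ and $\bar\nu=(x,y)$; write $\delta=dy\delta'$. Then
\[
\bar\rho'=d\,(n+xy\delta',\;y^2\delta'),
\]
and the two entries in the bracket are coprime. Hence $\sigma'$ together with
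$\rho'$ generates a sublattice of the same index in its saturation as does
$\sigma'$ together with $\rho$.

Each such step replaces some orbits of facets by finitely many orbits of smaller
multiplicity. The process therefore ends, with all facets regular.
\end{proof}

From now on, $C$ is a cone as in Lemma \ref{regular}.

\begin{lem}\label{dual}
Every non-zero $m\in C^\vee\cap M$ belongs to $\Theta$.
\end{lem}

\begin{proof}
The closure of $C$ is the dual of $\Gamma B\cup\Lambda^*$. The rays through that
set form a compact set, by Lemma \ref{dyn}(i), and an interior point of $C$ is
positive on all of them. So $m$ is a finite positive combination of elements of
$\Gamma B\cup\Lambda^*$. Such a combination lies in $\Theta$ unless it is a
multiple of a single $\lambda^*_\zeta$. By Lemma \ref{dyn}(iii), no such
multiple is a non-zero lattice point.
\end{proof}

\section{\it A cusp with boundary}

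Throughout this section, $k$ is $\Q$ or $\F_p$.

\begin{ntn}\label{fan}
For $\omega\in C$, set
$\psi(\omega):=\min\{\la m,\omega\ra:0\neq m\in C^\vee\cap M\}$. This function is
concave and $\Gamma$-invariant. It vanishes on the proper faces and is positive
on $\Int C$. On $P$ it is the minimum of finitely many of the forms $m$, by
Dickson's Lemma. By Lemmas \ref{dual} and \ref{dyn}(ii), each set
$\{\omega:\psi(\omega)=\la m,\omega\ra\}$ meets only finitely many translates of
$P\setminus\{0\}$. The domains of linearity of $\psi$ therefore form a rational
fan $\Sigma$ with support $C$. This fan is locally finite away from $0$, and has
finitely many $\Gamma$-orbits of cones. Its cones in the boundary are exactly
the proper faces of $C$.

Fix a closed ball $\cU\subseteq C^\vee\cap\Theta$ with centre $a_0$. Shrink
$\Gamma$ so that, for every $\gamma\neq1$ in $\Gamma$,
\begin{enumerate}
\item[(A)] no cone of $\Sigma$ meets both $\sigma\setminus\{0\}$ and
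$\gamma\sigma\setminus\{0\}$, for any $\sigma\in\Sigma$; and
\item[(B)] $\la\gamma m,v\ra>\la m,v\ra$ for all $m\in\cU$ and $v\in\cK$.
\end{enumerate}

Let $T$ be the toric variety of $\Sigma$ over $k$; it is locally of finite type.
Let $E$ be the effective Cartier divisor on $T$ defined by $\psi$, and let
$\partial$ be the reduced divisor of the boundary rays. The components of $E$
correspond to the interior rays. They are complete, and $\cO(-E)$ is ample on
each of them. The complement of $E$ is smooth, by Lemma \ref{regular}.

By (A), we can divide the formal completion of $T$ along $E$ by $\Gamma$, as in
\cite[\S 3]{Mumford}. The quotient is a connected Noetherian formal scheme $\fY$,
locally isomorphic to that completion. We keep the names $E$ and $\partial$ on
$\fY$. There $E$ is a projective scheme on which $\cO(-E)$ is ample. Set
$R:=H^0(\fY,\cO_\fY)$.

A section of $\cO(j\partial+nE)$ over $\fY$ has an expansion $\sum c_m\chi^m$ in
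characters on each maximal chart. These expansions agree across the walls of
$\Sigma$. So the sections are precisely the $\Gamma$-invariant series whose
exponents satisfy the usual inequalities on all rays of $\Sigma$, and which
converge $E$-adically on each chart. In particular, $R$ consists of all invariant
series with exponents in $C^\vee\cap M$. These always converge, because an
interior ray is bounded on only finite subsets of $C^\vee\cap M$. For
$m\in M\cap\Theta$, write $\theta_m:=\sum_{\gamma\in\Gamma}\chi^{\gamma m}$.
\end{ntn}

\begin{prop}\label{ring}
\begin{enumerate}
\item[(i)] The ring $R$ is a complete normal local domain of dimension $25$,
with residue field $k$. It is regular away from its maximal ideal $\fm$.
\item[(ii)] The formal scheme $\fY$ is the completion of a projective birational
morphism $Y\to\Spec R$. This morphism is an isomorphism away from $\fm$, and
$\fm\cO_Y=\cO_Y(-E)$.
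\item[(iii)] There are a normal affine $k$-domain $A$ and a maximal ideal $\fn$
such that $\Spec A$ is smooth away from $\fn$ and $\widehat{A_\fn}\cong R$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $\psi=m$ on a maximal cone $\sigma$. By (A), we have $\gamma m>m$ on
$\sigma\setminus\{0\}$ for $\gamma\neq1$. So $\theta_m$ is $\chi^m$ times a unit
on the chart of $\sigma$. Finitely many such $\theta_m$ therefore generate
$\cO(-E)$, and they define a proper adic morphism
$\fY\to\Spf k[[x_1,\dots,x_r]]$. By Grothendieck's Existence Theorem
\cite[(5.4.5), (5.1.4)]{EGA}, this is the completion of a projective morphism
from a scheme $Y$, and coherent sheaves on $\fY$ come uniquely from $Y$. Thus
$R=H^0(Y,\cO_Y)$ is finite over $k[[x_1,\dots,x_r]]$.

The completed local rings of $Y$ at closed points are completed local rings of
$T$. By excellence, $Y$ is normal of dimension $25$, and $Y\setminus E$ is
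regular. Since $Y$ is connected, $R$ is a normal domain. Its maximal ideal
consists of the series with no constant term, and these generate $\cO_Y(-E)$.
Over the punctured spectrum, the relatively ample sheaf $\cO_Y(-E)$ is trivial.
So $Y\to\Spec R$ is finite there, and hence is an isomorphism there. This proves
(i) and (ii).

Part (iii) is Artin's theorem \cite[Theorem 3.8]{Artin} that a complete local
$k$-algebra with residue field $k$ and an isolated singularity is the completion
of a local ring of a $k$-algebra of finite type.
\end{proof}

\begin{ntn}
For $j\geq0$, let $R(j\partial):=H^0(Y\setminus E,\cO(j\partial))$. This is a
finitely generated fractional ideal that contains $1$. It is the union over $n$
of the modules $H^0(\fY,\cO(j\partial+nE))$, so its elements are invariant
series.

For such a series $s\neq0$, and for $\omega\in\Int C$, let $\ord_\omega(s)$ be
the least value of $\la m,\omega\ra$ on the exponents $m$ of $s$. This is
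additive on products. As a function of $\omega$, it is finite and concave, and
therefore continuous. Note that $\ord_\omega(\fm)=\psi(\omega)$. If $\omega\in N$
is primitive, then $\ord_\omega$ is the valuation of a toric divisor over $Y$.
\end{ntn}

The convex hull of the limit set enters through the following lemma.

\begin{lem}\label{core}
We have $\ord_v(s)\geq0$ for all $v\in Q$ and all non-zero $s\in R(j\partial)$.
\end{lem}

\begin{proof}
Fix a generator $\rho$ of a ray of $\Sigma$. There is an $n$ such that each
exponent $m$ of $s$ satisfies $\la m,\gamma\rho\ra\geq-n$ for all
$\gamma\in\Gamma$. Divide by $|\gamma\rho|$ and let $\gamma\to\zeta$. Lemma
\ref{dyn}(i) gives $\la m,\lambda_\zeta\ra\geq0$ for every $\zeta\in Z$.
\end{proof}

Let $w$ be a divisorial valuation of $R$ centred at $\fm$. Its centre on $Y$ lies
in $E$, and $w$ extends to the completion of the local ring at that centre. After
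we lift the centre to $T$, the rule $\la m,\omega\ra=w(\chi^m)$ defines a point
$\omega\in N\cap C$. Since $\psi(\omega)=w(\fm)>0$, this point is interior. We
call $\omega$ a {\em weight of $w$}. The weights of $w$ form one $\Gamma$-orbit.
For every series $s$ as above, $w(s)\geq\ord_\omega(s)$. Equality holds if only
one term of $s$ has least order.

\begin{lem}\label{symm}
Let $m\in M\cap\Theta$, and set
$\varphi_m(\omega):=\min_{\gamma\in\Gamma}\la\gamma m,\omega\ra$. There is an
integer $J$ such that this minimum is attained at most $J$ times, for every
$\omega\in\Int C$. One value of $J$ serves for all $m\in\R_{>0}\cU$.

Let $e_i(m)$ be the $i$th elementary symmetric function of the family
$(\chi^{\gamma m})_{\gamma\in\Gamma}$, and set
\[
\fb(m):=\sum_{i=1}^J R\,e_i(m)^{J!/i}.
\]
Then $\fb(m)\subseteq R(j\partial)$ for some $j$, and $\fb(m)\subseteq R$ if
$m\in C^\vee$. For every $\omega\in\Int C$, we have
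$\ord_\omega\fb(m)=J!\,\varphi_m(\omega)$. If $\omega$ is a weight of $w$, then
also $w(\fb(m))=J!\,\varphi_m(\omega)$.
\end{lem}

\begin{proof}
The bound $J$ comes from Lemma \ref{dyn}(ii), applied to a compact cross-section
of $P$. The same lemma shows that the $\gamma m$ are uniformly bounded below on
the primitive generators of the rays of $\Sigma$, and that $e_i(m)$ converges on
each chart. This gives the inclusions. Every term of $e_i(m)$ has order at least
$i\varphi_m(\omega)$. If the minimum is attained exactly $i$ times, then exactly
one term of $e_i(m)$ has that order.
\end{proof}

\begin{lem}\label{canonical}
Identify $\widehat{A_\fn}$ with $R$ by any $k$-isomorphism, and put $X=\Spec A$.
\begin{enumerate}
\item[(i)] Let $k=\Q$. For each divisorial valuation $w$ centred at $\fn$,
\[
a_j(w)\geq-\tfrac1j\,w(R(j\partial))\geq0.
\]
The first inequality is an equality if $w=\ord_\omega$ for a primitive
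$\omega\in N\cap\Int C$. In particular, $X$ is log canonical.
\item[(ii)] Let $k=\F_p$ and $q=p^e$. Define
$\Phi_e(\sum c_m\chi^m):=\sum c_{qm}\chi^m$. Then $\Hom_R(F^e_*R,R)$ consists of
the maps $r\mapsto\Phi_e(sr)$ with $s\in R((q-1)\partial)$. In particular, $A$ is
$F$-pure.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Divisorial valuations centred at the closed point, the modules
$\cO_X(-jK_X)$, and orders of differential forms are all compatible with
completion, when one uses continuous differentials. The standard logarithmic top
form $\varpi$ of the torus is $\Gamma$-invariant, and so descends to $\fY$ and to
$Y$. Its divisor on $Y\setminus E$ is $-\partial$. Hence
\[
a_j(w)=1+w(\varpi)-\tfrac1j\,w(R(j\partial)).
\]
The form $\varpi$ has at most a simple pole along any divisor over a toric
variety, and it has a pole along every toric divisor. Finally,
$1\in R(j\partial)$.

(ii) The map $\Phi_e$ is the toric Frobenius splitting of $T$. It commutes with
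$\Gamma$, and so descends to $\fY$ and to $Y$. Its divisor on $Y\setminus E$ is
$(q-1)\partial$, as one sees in the completed local rings. Since
$\Hom_R(F^e_*R,R)$ is a reflexive $F^e_*R$-module of rank one, the description
follows. Also $\Phi_e(1)=1$.
\end{proof}

\section{\it The undecidability theorems}

\begin{ntn}\label{input}
Fix an integer $J$ that serves for $\R_{>0}\cU$ in Lemma \ref{symm}, and put
$I:=J!$. Fix also an integer $\ell_0$ such that
$\ell_0\psi(v)\geq I\la a_0,v\ra$ for all $v\in\cK$.

Given a non-empty word $u$ over $\cT$, choose a positive integer $n$ with
$a_0-m_u/n\in\cU$. Set $a:=na_0$, $a':=a-m_u$ and $\ell:=n\ell_0$, and define
\[
\fa_u:=\fb(a)+\fb(a')+\fm^\ell.
\]
This is an $\fm$-primary ideal of $R$. Let $f_u\in R$ be any element that is
congruent to $\theta_{Ia}$ modulo $\fm^{\ell+1}$.
\end{ntn}

\begin{prop}\label{dichotomy}
\begin{enumerate}
\item[(i)] If $u$ does not halt, then $0<\ord_v(f_u)\leq\ord_v(\fa_u)$ for some
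$v\in Q$.
\item[(ii)] If $u$ halts, then there is $j\geq1$ with the following property. For
every divisorial valuation $w$ centred at $\fm$, the numbers $w(f_u)-w(\fa_u)$
and $-w(R(j\partial))$ are non-negative, and they are not both zero.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By Proposition \ref{encode}, there is $v\in\cK$ with $\la m_u,v\ra=0$.
Condition \ref{fan}(B) gives $\varphi_a(v)=\varphi_{a'}(v)=\la a,v\ra$. Also
$\ord_v(\fm^\ell)=\ell\psi(v)\geq I\la a,v\ra$. Therefore $\ord_v(\fa_u)$ and
$\ord_v(f_u)$ are both equal to $I\la a,v\ra$.

(ii) By Proposition \ref{encode}, $m_u$ lies in the open cone $\Theta$. So
$\mu:=bm_u-a$ lies in $\Theta$ for some positive integer $b$. Choose $j$ with
$\fb(\mu)\subseteq R(j\partial)$.

Given $w$, choose its weight $\omega$ so that
$\varphi_a(\omega)=\la a,\omega\ra$. By Lemma \ref{symm},
\begin{align*}
w(f_u)&\geq\min\{I\la a,\omega\ra,\ (\ell+1)w(\fm)\},\\
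w(\fa_u)&\leq\min\{I\la a,\omega\ra,\ I\la a,\omega\ra-I\la m_u,\omega\ra,\
\ell w(\fm)\}.
\end{align*}
Thus $w(f_u)\geq w(\fa_u)$, and the inequality is strict if
$\la m_u,\omega\ra>0$. If instead $\la m_u,\omega\ra\leq0$, then
$\la\mu,\omega\ra<0$, and so $w(R(j\partial))\leq w(\fb(\mu))<0$. In every case
$w(R(j\partial))\leq0$, because $1\in R(j\partial)$.
\end{proof}

We must now transfer $\fa_u$ and $f_u$ to $A$ by an algorithm. The algorithm may
contain finitely many fixed data, such as a presentation of $A$ and the constants
in the estimates below. We need only to know that these data exist.

\begin{lem}\label{effective}
There is an algorithm that, given $u$, produces an $\fn$-primary ideal $\fa$ of
$A$ and an element $f\in A$ with the following property. For some $k$-isomorphism
$\widehat{A_\fn}\cong R$, we have $\fa R=\fa_u$ and
$f\equiv\theta_{Ia}\pmod{\fm^{\ell+1}}$.
\end{lem}

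\begin{proof}
Fix a primitive $\omega\in N\cap\Int C$. By the Izumi--Rees Theorem \cite{Rees},
there is a constant $d$ such that every $r\in R$ with $\ord_\omega(r)\geq di$
lies in $\fm^i$. The bound in Lemma \ref{dyn}(ii) lets us expand $\theta_m$ and
$e_i(m)$ to any prescribed $\omega$-order. It applies when $m$ lies in
$\R_{>0}\cU$, or in a fixed finite set for which the $\theta_m$ generate $\fm$.
Linear algebra therefore computes each finite-dimensional algebra $R/\fm^i$,
together with the images of $\fa_u$ and $\theta_{Ia}$ in it.

The ideal that defines the non-smooth locus of $A$ contains some power $\fn^h$.
Elkik's theorem \cite[Th\'eor\`eme 1]{Elkik} provides constants $i_0$ and $r$
with the following property. Suppose that $i>i_0$, and that $A\to R/\fm^i$ is a
$k$-homomorphism under which this ideal generates an ideal containing
$\fm^h/\fm^i$. Then there is a $k$-homomorphism $A\to R$ that agrees with it
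modulo $\fm^{i-r}$.

Take $i>\max\{i_0,h,\ell+1+r\}$. Search through all $k$-homomorphisms
$A\to R/\fm^i$ for a surjective one that maps $\fn$ into $\fm/\fm^i$. The search
ends, by Proposition \ref{ring}(iii). Elkik's theorem then gives a homomorphism
$A\to R$ that agrees with the one we have found modulo $\fm^{\ell+1}$. It induces
a surjection $\widehat{A_\fn}\to R$ of domains of the same dimension, which must
be an isomorphism. We know this isomorphism modulo $\fm^{\ell+1}$, and that is
enough to compute $\fa$ and $f$.
\end{proof}

\begin{thm}\label{main}
Let $k=\Q$, and let $X=\Spec A$ be the normal, log canonical variety of
Proposition\/ {\rm\ref{ring}}. No algorithm decides, given $f\in A$ and an
$\fn$-primary ideal $\fa$, whether $f\in\cJ(X,\fa)$.
\end{thm}

\begin{proof}
Let $\fa$ and $f$ be produced from $u$ by Lemma \ref{effective}. In view of
\ref{tag}, it is enough to show that $f\in\cJ(X,\fa)$ if and only if $u$ halts.

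Suppose that $u$ halts, and take $j$ as in Proposition \ref{dichotomy}(ii). For
$w$ centred at $\fn$, Lemma \ref{canonical}(i) gives $w(f)+a_j(w)>w(\fa)$. Every
other $w$ with a centre on $X$ has that centre in the smooth locus, so that
$a_j(w)>0=w(\fa)$. Hence $f\in\cJ_j(X,\fa)$.

Conversely, suppose that $f\in\cJ_j(X,\fa)$ for some $j$. Since one log
resolution serves for all exponents, $f\in\cJ_j(X,\fa^{1+\epsilon})$ for some
$\epsilon>0$. By Lemma \ref{canonical}(i),
\[
\ord_\omega(f)-\tfrac1j\ord_\omega(R(j\partial))\geq(1+\epsilon)\ord_\omega(\fa)
\]
for all $\omega\in N\cap\Int C$. By homogeneity and continuity, this holds
throughout $\Int C$. Lemma \ref{core} now gives
$\ord_v(f)\geq(1+\epsilon)\ord_v(\fa)$ for all $v\in Q$. By Proposition
\ref{dichotomy}(i), the word $u$ halts.
\end{proof}

\begin{cor}\label{noideal}
No algorithm computes $\cJ(X')$ from the equations of a normal affine variety
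$X'$ over $\Q$.
\end{cor}

\begin{proof}
Given $\fa$ as in Theorem \ref{main}, let $g_1,\dots,g_r$ generate $\fa^2$. Put
$G:=\sum y_ig_i$, a function on $V:=X\times\mathbb A^r$. Let $\widetilde X$ be a
log resolution that computes $\cJ_j(X,\fa)$. On $\widetilde X\times\mathbb A^r$,
the divisor of $G$ is the divisor of $\fa^2$ plus a hypersurface that is smooth
over $\widetilde X$. Hence $\cJ_j(V,G^{1/2})=\cJ_j(X,\fa)\cO_V$.

The divisor of $G$ on $V$ is reduced and non-zero. So the double cover
$\pi:X'\to V$ given by $z^2=G$ is a normal variety. It is flat over $V$, and
$K_{X'}=\pi^*(K_V+\frac12\operatorname{div}G)$. Let $j$ be even, and let $w'$ be
a divisorial valuation of $X'$ whose restriction to $V$ is $dw$. The ramification
formula gives $a_j(w')=d\,(a_j(w)-\frac12w(G))$. Consequently, an element
$f\in A$ lies in $\cJ(X')$ if and only if it lies in $\cJ(X,\fa)$. An algorithm
for $\cJ(X')$ would therefore contradict Theorem \ref{main}.
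\end{proof}

We end with the corresponding statement about test elements.

\begin{rmds}\label{tau}
Let $k=\F_p$. Big test ideals commute with localization and completion
\cite[\S 3]{HT}. Each non-zero element of $\fm$ has a power $c$ that is a big
$\fa$-test element for every non-zero ideal $\fa$ of $R$
\cite[Theorem 1.7]{HY}. For such a $c$,
\[
\tau(R,\fa)=\sum_{e\geq0}\ \sum_{\phi\in\Hom_R(F^e_*R,R)}
\phi\big(F^e_*(c\,\fa^{p^e})\big),
\]
by \cite[Lemma 2.1]{HT}. In particular, there is an integer $h$ such that
$\phi(F^e_*(\fm^h\fa^{p^e}))\subseteq\tau(R,\fa)$ for all $e$ and $\phi$.
\end{rmds}

\begin{thm}\label{mainp}
Let $k=\F_p$, and let $A$ be the normal $F$-pure domain of Proposition\/
{\rm\ref{ring}}. No algorithm decides, given $f\in A$ and an $\fn$-primary ideal
$\fa$, whether $f\in\tau(A,\fa)$.
\end{thm}

\begin{proof}
The ideal $\tau(A,\fa)$ is trivial away from $\fn$. By Lemma \ref{effective}, it
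is enough to show that $f:=f_u$ lies in $\tau(R,\fa_u)$ if and only if $u$ halts.
Write $\fa:=\fa_u$ and $q:=p^e$.

Suppose that $u$ does not halt, and take $v$ as in Proposition
\ref{dichotomy}(i). By Lemmas \ref{canonical}(ii) and \ref{core}, we have
$\ord_v(\phi(F^e_*r))\geq\ord_v(r)/q$ for all $\phi$ and $r$. Since
$\ord_v(c)>0$, the formula in \ref{tau} shows that every element of $\tau(R,\fa)$
has order greater than $\ord_v(\fa)$. So $f\notin\tau(R,\fa)$.

Suppose that $u$ halts. Take $j$ as in Proposition \ref{dichotomy}(ii), and put
$\fd:=R(j\partial)$. The normalization of the multi-Rees algebra of $\fm$, $\fd$
and $\fa$ is module-finite over that algebra. So there is an integer $r$ such
that
\[
\overline{\fm^x\fd^y\fa^z}\subseteq\fm^{x-r}\fa^{z-r}R(jy\partial)
\qquad\text{for all }x,z\geq r\text{ and }y\geq0.
\]
Take $x=h+r+\ell r$, $y=\lfloor(q-1)/j\rfloor$ and $z=q$. The normalized blow-up
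of $\fm\fd\fa$ has finitely many prime divisors $w$ over $\fm$. By Proposition
\ref{dichotomy}(ii), when $q$ is large they all satisfy
\[
q\,w(f)\geq x\,w(\fm)+y\,w(\fd)+q\,w(\fa).
\]
The remaining prime divisors satisfy this too, because for them
$w(\fm)=w(\fa)=0$ and $w(\fd)\leq0$. As $\fm^\ell\subseteq\fa$, we obtain
\[
f^q\in\overline{\fm^x\fd^y\fa^q}\subseteq\fm^h\fa^q\,R((q-1)\partial).
\]
Therefore $f=\Phi_e(f^q)$ belongs to $\tau(R,\fa)$, by Lemma \ref{canonical}(ii)
and \ref{tau}.
\end{proof}

\end{document}
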